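\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}

\title{Strong convergence for complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the regular representation of a uniform arithmetic lattice of simplest type in $\mathrm{PU}(n,1)$ is a strong limit of unitary representations with finite image, so that its reduced $C^*$-algebra is MF. The same holds for every uniform arithmetic lattice in $\mathrm{SO}_0(n,1)$ with $n\geq 4$, $n\neq 7$.
\end{abstract}

\maketitle

For a countable group $\La$, write $\lambda$ for the left regular representation. A sequence $\rho_m$ of finite dimensional unitary representations of $\La$ \emph{converges strongly} if $\|\rho_m(a)\|\to\|\lambda(a)\|$ for every $a\in\CC[\La]$. Such a sequence embeds $C^*_r(\La)$ in a quotient $\prod M_{d_m}(\CC)/\bigoplus M_{d_m}(\CC)$. A $C^*$-algebra with an embedding of this kind is called MF.

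Throughout, $S$ is real hyperbolic $n$-space with $n\geq4$, or complex hyperbolic $n$-space with $n\geq 2$, scaled so that its largest sectional curvature is $-1$. Put $G=\Isom_0(S)$, and let $\eta$ be $n-1$ in the real case and $2n$ in the complex case. The spectrum of the Laplacian of $S$ begins at $\eta^2/4$.

Let $\bG$ be a simply connected, absolutely almost simple group over a totally real number field $k$. Suppose that its group of points $\tilde G$ at one archimedean place is a finite cover of $G$, and that $\bG$ is compact at the other archimedean places. A \emph{congruence lattice} is a group $\La=\bG(k)\cap K$, where $K$ is a compact open subgroup of the finite adelic points of $\bG$. When $\La$ is torsion-free we identify it with its image in $G$.

\begin{theorem}\label{main}
Let $\La<G$ be a uniform torsion-free congruence lattice with $b_1(\La)>0$. Then there are normal congruence subgroups $\La_m\lhd\La$, and subgroups $\La'_m\lhd\La_m$ of prime index, such that the representations of $\La$ on $\ell^2(\La/\La'_m)\ominus\ell^2(\La/\La_m)$ converge strongly.
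\end{theorem}

\begin{proof}
As in Agol's note \cite{Ag}, we translate one harmonic form by elements of the commensurator, and push the translates down to a common finite cover $S/\La_m$. We will show that so few words have zero period against all of the translates that a random combination of them defines a suitable $\La'_m$.

The integer $m$ is always large. The letter $C$ stands for constants which do not depend on $m$ and may change from line to line. Fix $o\in S$, and put $|\gamma|=d(o,\gamma o)$.

\medskip\noindent\emph{Step 1: the translates.}
Fix a $k$-embedding of $\bG$ in a special linear group. By Chebotarev's theorem there is a finite place $v$ at which $\bG$ splits and $K=K_v\times K^v$, with $K_v=\bG(\mathcal O_v)$. The group $G_v=\bG(k_v)$ has rank at least two, so it has property (T) \cite[Theorem 1.6.1]{BHV}. The group $\Delta=\bG(k)\cap K^v$ is a lattice in $\tilde G\times G_v$, and $\La=\Delta\cap K_v$. By strong approximation \cite[Theorem 7.12]{PR}, $\Delta$ projects densely to both factors. Hence $G_v$ acts ergodically on $Y=\Delta\backslash(\tilde G\times G_v)$, and $Y/K_v=\La\backslash\tilde G$.

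Let $\Omega$ be a compact symmetric generating set of $G_v$ which contains $K_v$ and is a union of double cosets of $K_v$. By property (T), averaging over $\Omega$ is an operator of norm $\theta_0<1$ on the functions of mean zero in $L^2(Y)$. On functions on $\La\backslash G$, the $m$th power of this operator has the form
\[
T_mf(g)=\sum_{\delta\in D_m}\nu_m(\delta)f(\delta g).
\]
Here $D_m\subset\La\backslash\Delta$ is the finite set of cosets with a representative in $\Omega^m$, and $\nu_m$ is a probability measure with support $D_m$. Both are invariant under right multiplication by $\La$.

Give $G$ a left invariant Riemannian metric and $\La\backslash G$ its invariant probability measure. Let $\|f\|_{\rm Lip}$ be the sum of $\sup|f|$ and the Lipschitz constant of $f$. If $\|f\|_{\rm Lip}\leq1$, then $u=T_mf-\int f$ is $1$-Lipschitz, $\sup |u|\leq 2$, and $\|u\|_2\leq\theta_0^m$. Integrating $u^2$ over a ball around a maximum of $|u|$ gives $\sup|u|^{2+\dim G}\leq C\|u\|_2^2$. So there is $\theta<1$ such that
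\begin{equation}\label{equi}
\sup\Big|T_mf-\int f\Big|\leq C\theta^m\|f\|_{\rm Lip}
\end{equation}
for every Lipschitz function $f$.

The matrix entries of elements of $\Omega^m$ have valuation at least $-cm$, for some positive integer $c$. Let $\La_m$ consist of the elements of $\La$ which are congruent to $1$ modulo the $2cm$-th power of the prime $v$. These groups are normal in $\La$, they decrease to the trivial group, and
\begin{equation}\label{index}
[\La:\La_m]\leq C^m,\qquad \delta\La_m\delta^{-1}\subset\La\quad\text{for }\delta\in D_m.
\end{equation}

Choose a non-zero homomorphism $\phi:\La\to\ZZ$, and lift the harmonic $1$-form representing it to a form $\omega=dh$ on $S$. Thus $h$ is a harmonic function with $h(\gamma x)-h(x)=\phi(\gamma)$ for $\gamma\in\La$. Put $B=\sup|\omega|$. For a unit tangent vector $\xi$ and points $x,y\in S$, define vectors in the real Hilbert space $\ell^2(D_m,\nu_m)$ by
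\[
e(\xi)=\big(\omega(\delta\xi)\big)_{\delta\in D_m},\qquad
P(x,y)=\big(h(\delta y)-h(\delta x)\big)_{\delta\in D_m}.
\]
The vector $P(x,y)$ is the integral of $e$ along the geodesic $[x,y]$. We have
\[
\|e(\xi)\|\leq B,\qquad \|P(x,y)\|\leq B\,d(x,y),\qquad P(x,y)+P(y,z)=P(x,z).
\]
Moving $\xi,x,y$ by an element of $\La$ changes $e(\xi)$ and $P(x,y)$ by one and the same permutation of coordinates, and this permutation preserves $\nu_m$.

For $\gamma\in\La_m$, the vector
\[
\Phi(\gamma)=P(x,\gamma x)=\big(\phi(\delta\gamma\delta^{-1})\big)_{\delta\in D_m}
\]
does not depend on $x$. Its coordinates are integers of absolute value at most $B|\gamma|$. The map $\Phi:\La_m\to\ZZ^{D_m}$ is a homomorphism, and conjugating $\gamma$ by an element of $\La$ permutes the coordinates of $\Phi(\gamma)$. So $N=\ker\Phi$ is normal in $\La$.

\medskip\noindent\emph{Step 2: correlations.}
We compare the inner products $\langle e(\xi),e(\xi')\rangle$ with the $G$-invariant kernel
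\[
\kappa(\xi,\xi')=\int_{\La\backslash G}\omega(g\xi)\,\omega(g\xi')\,dg .
\]
Write $d(\xi,\xi')$ for the distance between the base points, and fix a unit vector $\xi_0$ at $o$. Since $G$ is transitive on unit vectors, $\xi=g\xi_0$ and $\xi'=gg'\xi_0$ for some $g,g'\in G$. Then $\langle e(\xi),e(\xi')\rangle=T_mf(g)$, where $f(g)=\omega(g\xi_0)\omega(gg'\xi_0)$. The integral of $f$ is $\kappa(\xi,\xi')$, and
\[
\|f\|_{\rm Lip}\leq C(1+\|\mathrm{Ad}(g')^{-1}\|)\leq Ce^{Cd(\xi,\xi')}.
\]
By \eqref{equi}, we may fix $\varepsilon>0$ so that, with $R=\varepsilon m$,
\begin{equation}\label{close}
\big|\langle e(\xi),e(\xi')\rangle-\kappa(\xi,\xi')\big|\leq C\theta^{m/2}
\qquad\text{whenever } d(\xi,\xi')\leq2R .
\end{equation}

To estimate $\kappa$, consider the smooth function
\[
(x,y)\mapsto\int_{\La\backslash G}\big(h(gx)-h(gy)\big)^2\,dg .
\]
It is $G$-invariant, so it equals $\psi(d(x,y))$ for a smooth even function $\psi$. Differentiating once in each variable gives $\kappa(\xi,\xi')=-\frac12\partial_\xi\partial_{\xi'}\psi(d(x,y))$. As $h$ is harmonic, applying $\operatorname{div}\operatorname{grad}$ in the variable $y$ gives the constant $2\alpha$, where $\alpha>0$ is the mean of $|\omega|^2$. If $J(r)$ is the area of a sphere of radius $r$, the divergence theorem gives
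\[
\psi'(r)=\frac{2\alpha}{J(r)}\int_0^rJ,\qquad \psi''=2\alpha-\psi'J'/J .
\]
Now $J(r)$ is a multiple of $\sinh^{n-1}r$ or of $\sinh^{2n-1}r\cosh r$. Therefore $\psi'(r)>0$ for $r>0$, and as $r\to\infty$ we have $\psi'(r)=2\alpha/\eta+O(e^{-2r})$ and $\psi''(r)=O(e^{-2r})$. The Rauch comparison theorem gives $|\partial_\xi\partial_{\xi'}d(x,y)|\leq1/\sinh d(x,y)$. Since $\kappa$ is bounded, the chain rule now shows that
\begin{equation}\label{decay}
|\kappa(\xi,\xi')|\leq Ce^{-d(\xi,\xi')} .
\end{equation}

Let $\sigma:[0,r]\to S$ be a unit speed geodesic with $r\geq1$, and let $t\in[0,r]$. Then $\kappa(\sigma'(t),\sigma'(s))=\frac12\psi''(s-t)$, and so
\[
\int_0^r\kappa(\sigma'(t),\sigma'(s))\,ds=\tfrac12\big(\psi'(t)+\psi'(r-t)\big)\geq3\beta,
\]
where $\beta=\frac16\inf_{s\geq1/2}\psi'(s)>0$. Combining this with \eqref{close}, we get
\begin{equation}\label{peak}
\langle e(\xi),P(x,y)\rangle\geq2\beta
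\end{equation}
whenever $1\leq d(x,y)\leq R$ and $\xi$ is a forward unit tangent vector of $[x,y]$.

\medskip\noindent\emph{Step 3: a period vector correlates with few places.}
Put $L=2mR$, and let $z\in S$ satisfy $d(o,z)\leq L$. Let $Z(z)$ consist of $o$ and of those points $x$ with $d(o,x)\leq R$ at which some unit vector $\xi$ satisfies $|\langle e(\xi),P(o,z)\rangle|\geq\beta$. This is a closed set. Fix $r_0\geq1$ such that every point of $S$ lies within $r_0$ of the orbit $\La o$, and put
\[
A(z)=\{a\in\La : d(ao,Z(z))\leq r_0\}.
\]
We claim that
\begin{equation}\label{few}
|A(z)|\leq m^C .
\end{equation}

Take a maximal $(5\log m)$-separated subset $x_1,\dots,x_p$ of $Z(z)\setminus\{o\}$. Choose unit vectors $\xi_j$ at $x_j$ with $\langle e(\xi_j),P(o,z)\rangle\geq\beta$. We have $\|P(o,z)\|\leq BL\leq Cm^2$. The Cauchy--Schwarz inequality, together with \eqref{close} and \eqref{decay}, gives
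\[
p^2\beta^2\leq Cm^4\Big\|\sum_je(\xi_j)\Big\|^2\leq Cm^4\big(p+p^2(m^{-5}+\theta^{m/2})\big).
\]
For large $m$ this forces $p\leq Cm^4$. The set $Z(z)$ is covered by $p+1$ balls of radius $5\log m$, and a ball of radius $t$ contains at most $Ce^{\eta t}$ points of $\La o$. This proves \eqref{few}.

\medskip\noindent\emph{Step 4: words with zero periods.}
Let $E$ be a subset of $\{\gamma\in\La:|\gamma|\leq R\}$. Let $W$ be the set of words $(s_1,\dots,s_{2m})\in E^{2m}$ with $s_1\cdots s_{2m}\in N$. We claim that
\begin{equation}\label{count}
|W|\leq\big(m^C|E|\big)^m,
\end{equation}
with $C$ independent of $E$.

Fix a word in $W$ and an index $i$, and put
\[
s=s_i,\qquad z=(s_1\cdots s_{i-1})^{-1}o,\qquad w=s_{i+1}\cdots s_{2m}o .
\]
Both $z$ and $w$ lie within $L$ of $o$. The element $s_i\cdots s_{2m}s_1\cdots s_{i-1}$ belongs to $N$ and carries $z$ to $sw$. So $P(z,sw)=0$, which says that
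\[
P(o,so)=P(o,z)-P(so,sw).
\]

Suppose that $|s|\geq1$, and let $\xi$ be the forward unit tangent vector of $[o,so]$ at a point $x$. By \eqref{peak}, at least one of the numbers
\[
\langle e(\xi),P(o,z)\rangle,\qquad
\langle e(\xi),P(so,sw)\rangle=\langle e(s^{-1}\xi),P(o,w)\rangle
\]
has absolute value at least $\beta$. Thus $x$ lies in $Z(z)$ or in $sZ(w)$. These two closed sets cover $[o,so]$, and they contain $o$ and $so$ respectively. Hence they share a point of the segment. Choose $a_i\in\La$ with $a_io$ within $r_0$ of that point. If $|s|<1$, take $a_i=1$ instead. In both cases, setting $b_i=s_i^{-1}a_i$, we have
\[
a_i\in A(z),\qquad b_i\in A(w),\qquad d(a_io,[o,s_io])\leq r_0 .
\]
Note that $z$ depends only on the letters before $s_i$, and $w$ only on the letters after it.

Make such choices once for each word. Now pick a word uniformly at random from $W$, which we may assume is non-empty, and write $H$ for Shannon entropy. By \eqref{few},
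\[
H(s_i\mid s_1,\dots,s_{i-1})\leq H(a_i\mid s_1,\dots,s_{i-1})+H(s_i\mid a_i)\leq C\log m+H(s_i\mid a_i).
\]
In the same way, $H(s_i\mid s_{i+1},\dots,s_{2m})\leq C\log m+H(s_i\mid b_i)$. Any two of $s_i,a_i,b_i$ determine the third, and given $s_i$ there are at most $CR$ possibilities for $a_i$. So
\[
H(s_i\mid a_i)+H(s_i\mid b_i)=H(b_i\mid a_i)+H(a_i\mid b_i)\leq H(a_i,b_i)\leq\log(CR|E|).
\]
Expand the entropy $\log|W|$ of the word by the chain rule, once from the left and once from the right, and add. The result is
\[
2\log|W|\leq2m\big(C\log m+\log(CR|E|)\big),
\]
which is \eqref{count}.

\medskip\noindent\emph{Step 5: a random character.}
Choose a prime $q$ with $BL<q\leq Cm^2$, and pick $t\in(\ZZ/q)^{D_m}$ uniformly at random. Define a character of $\La_m$ and a representation of $\La$ by
\[
\chi(\gamma)=\exp\Big(\frac{2\pi i}{q}\sum_{\delta\in D_m}t_\delta\,\phi(\delta\gamma\delta^{-1})\Big),
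\qquad
\rho_m=\bigoplus_{j=1}^{q-1}\Ind_{\La_m}^{\La}\chi^j .
\]
By \eqref{index}, $\dim\rho_m\leq C^m$.

Since $\La_m$ is normal, $\tr\rho_m(\gamma)=0$ for $\gamma\notin\La_m$. If $\gamma\in N$, then $\rho_m(\gamma)$ is the identity. If $\gamma\in\La_m\setminus N$ and $|\gamma|\leq L$, then $\Phi(\gamma)$ is non-zero modulo $q$, because its coordinates are smaller than $q$ in absolute value. The same is true for all conjugates of $\gamma$ in $\La$, so each $\chi^j$ has expectation zero on each conjugate. Hence
\[
\EE\tr\rho_m(\gamma)=\dim\rho_m\cdot 1_N(\gamma)\qquad\text{for }|\gamma|\leq L .
\]

Let $f\in\CC[\La]$ be self-adjoint and supported on a set $E$ as in Step 4. Expanding $f^{2m}$ and using \eqref{count}, we find
\[
\EE\|\rho_m(f)\|^{2m}\leq\EE\tr\rho_m(f^{2m})\leq C^m\|f\|_\infty^{2m}\big(m^C|E|\big)^m .
\]
Therefore $(\EE\|\rho_m(f)\|^{2m})^{1/2m}\leq m^C\|f\|_\infty|E|^{1/2}$.

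Suppose that $\|f\|_2=1$, and split $f$ into its restrictions to the sets
\[
E_j=\{\gamma:2^{-j-1}<|f(\gamma)|\leq2^{-j}\},\qquad j\geq0 .
\]
The pieces are self-adjoint. Since $|E_j|\leq\min(4^{j+1},e^{Cm})$, we have $\sum_j2^{-j}|E_j|^{1/2}\leq Cm$. Apply the l.h.s.\ bound above to each piece and use Minkowski's inequality. This gives
\begin{equation}\label{rd}
\big(\EE\|\rho_m(f)\|^{2m}\big)^{1/2m}\leq m^C\|f\|_2
\end{equation}
for every self-adjoint $f$ supported on $\{|\gamma|\leq R\}$.

\medskip\noindent\emph{Step 6: strong convergence.}
Let $a\in\CC[\La]$ be non-zero and supported on $\{|\gamma|\leq r\}$, with $r\geq1$. Apply \eqref{rd} to $f=(a^*a)^p$, where $p=\lfloor R/2r\rfloor$. We have $\|\rho_m(f)\|=\|\rho_m(a)\|^{2p}$ and $\|f\|_2\leq\|\lambda(a)\|^{2p}$. By Markov's inequality, for each $\tau>0$ the probability that $\|\rho_m(a)\|>e^\tau\|\lambda(a)\|$ is at most $(m^Ce^{-2p\tau})^{2m}$. As $p$ grows linearly in $m$, these probabilities are summable.

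Apply the Borel--Cantelli lemma for rational $\tau$ and for $a$ with coefficients in $\mathbb Q(i)$. We obtain a choice of the characters $\chi$, one for each $m$, such that
\[
\limsup_{m\to\infty}\|\rho_m(a)\|\leq\|\lambda(a)\|
\]
for all such $a$. This extends to all $a\in\CC[\La]$, since $\|\rho_m(a)\|\leq\|a\|_1$.

For the opposite inequality, fix $p$. The groups $\La_m$ decrease to the trivial group, so for large $m$ the normalized trace of $\rho_m((a^*a)^p)$ is the coefficient of the identity in $(a^*a)^p$. The $2p$-th root of this coefficient is thus a lower bound for $\liminf\|\rho_m(a)\|$, and it tends to $\|\lambda(a)\|$ as $p\to\infty$. Hence $\rho_m$ converges strongly.

Finally, $\La$ is not amenable, so for large $m$ the representation $\rho_m$ has no non-zero invariant vector. In particular $\chi$ is non-trivial, and $\La'_m=\ker\chi$ has index $q$ in $\La_m$. Inducing in stages identifies $\rho_m$ with $\ell^2(\La/\La'_m)\ominus\ell^2(\La/\La_m)$.
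\end{proof}

An arithmetic lattice in $\mathrm{PU}(n,1)$ is \emph{of simplest type} if it comes from a hermitian form over a CM field. The \emph{new} eigenvalues of a finite cover $M'\to M$ are those of the Laplacian acting on functions which are orthogonal to all pullbacks from $M$.

\begin{theorem}\label{lattices}
Let $\Gamma$ be a uniform arithmetic lattice of simplest type in $\mathrm{PU}(n,1)$, $n\geq2$, or any uniform arithmetic lattice in $\mathrm{SO}_0(n,1)$, $n\geq4$, $n\neq7$. Then $\Gamma$ has a strongly converging sequence of unitary representations with finite image, and $C^*_r(\Gamma)$ is MF. Moreover, there are closed congruence manifolds $M_m$ commensurable with $S/\Gamma$, and cyclic covers $M'_m\to M_m$ of prime degree, all of whose new eigenvalues are at least $\eta^2/4-o(1)$.
\end{theorem}

\begin{proof}
The group $\Gamma$ is commensurable with a congruence lattice $\La$ having $b_1(\La)>0$. In the complex case this is a theorem of Kazhdan \cite{Ka}; see also \cite[Chapter VIII]{BW}. In the real case it is due to Millson \cite{Mi} and Li and Millson \cite{LiM}. Passing to a congruence subgroup, we may take $\La$ torsion-free. Let $\rho_m$ be the representations of Theorem \ref{main}. They have finite image.

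An injective $*$-homomorphism of $C^*$-algebras is isometric on matrices of every size. Applying this to the embedding of $C^*_r(\La)$ defined by any subsequence of the $\rho_m$, we see that
\begin{equation}\label{matrix}
\Big\|\sum_\gamma A_\gamma\otimes\rho_m(\gamma)\Big\|\to\Big\|\sum_\gamma A_\gamma\otimes\lambda(\gamma)\Big\|
\end{equation}
for every finite sum with matrix coefficients $A_\gamma$. By approximation in norm, \eqref{matrix} also holds when the $A_\gamma$ are compact operators.

Restrict $\rho_m$ to $\Gamma\cap\La$ and induce to $\Gamma$. In the induced representation, an element of $\CC[\Gamma]$ acts as $\rho_m$ applied to a fixed matrix over $\CC[\Gamma\cap\La]$. The same procedure turns the regular representation of $\La$ into a multiple of that of $\Gamma$. So \eqref{matrix} gives the first assertion.

For the second, take $M_m=S/\La_m$ and $M'_m=S/\La'_m$. The new eigenvalues are the eigenvalues of the Laplacian of $S/\La$ twisted by $\rho_m$. Let $u(x,y)\geq0$ be a non-zero continuous kernel on $S$ which depends only on $d(x,y)$ and vanishes when $d(x,y)$ is large. It multiplies an eigenfunction with eigenvalue $\mu$ by its spherical transform $\hat u(\mu)$. The function $\hat u$ is positive and strictly decreasing on $[0,\eta^2/4]$, and $\hat u(\eta^2/4)$ is the norm of $u$ as an operator on $L^2(S)$.

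Let $F$ be a bounded fundamental domain for $\La$, and let $A_\gamma$ be the compact operator on $L^2(F)$ with kernel $u(x,\gamma y)$. Only finitely many $A_\gamma$ are non-zero. The kernel $u$ acts on twisted functions as $\sum A_\gamma\otimes\rho_m(\gamma)$, and on $L^2(S)$ as $\sum A_\gamma\otimes\lambda(\gamma)$. By \eqref{matrix}, the norms of the former operators tend to $\hat u(\eta^2/4)$. Hence for each $\mu<\eta^2/4$ and all large $m$, there is no new eigenvalue in $[0,\mu]$.
\end{proof}

\noindent{\bf Remark:} MF algebras were introduced by Blackadar and Kirchberg \cite{BK}, and the problem of deciding which groups have strongly converging representations is surveyed in \cite{Ma}. Free groups were treated by Haagerup and Thorbj{\o}rnsen \cite{HT}, and with permutation representations by Bordenave and Collins \cite{BC}. Surface groups and limit groups were treated by Louder and Magee \cite{LoM}. On the other hand, $\mathrm{SL}_4(\ZZ)$ has no such representations \cite{MS}.

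The closest earlier result that we know is that of Magee and Thomas \cite{MT}. They construct strongly converging unitary representations of every group which virtually embeds in a right-angled Artin group. This covers closed hyperbolic $3$-manifold groups and, by \cite{BHW}, the uniform lattices in $\mathrm{SO}_0(n,1)$ which come from quadratic forms. It cannot cover any uniform lattice in $\mathrm{PU}(n,1)$ with $n\geq2$, since no such lattice embeds in a right-angled Artin group \cite{Py}. To our knowledge, both strong convergence and the MF property were open for these lattices. The same goes for the lattices in $\mathrm{SO}_0(n,1)$, $n\geq5$ odd, which come from quaternion algebras and contain no totally geodesic hypersurface.

The congruence hypothesis in Theorem \ref{main} supplies the spectral gap behind \eqref{equi} and the index bound \eqref{index}. The argument does not treat non-uniform lattices, or lattices all of whose congruence subgroups have finite abelianization. It also gives no information on the eigenvalues of $M_m$ itself, so we do not claim that the first non-zero eigenvalue of $M'_m$ tends to $\eta^2/4$.

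\medskip

\noindent{\bf Acknowledgements:} The starting point of this paper is Agol's argument \cite{Ag}, found independently by Venkataramana \cite{Ve}, that the commensurator translates of a non-invariant harmonic form span an infinite dimensional space. Steps 1 and 2 are a quantitative form of it, in which equidistribution of Hecke points, as in \cite{COU}, takes the place of density of the commensurator. Bounding new eigenvalues by the moments of a random character is familiar from lifts of graphs \cite{BL,MOP}. The cutting of each letter in Step 4 is modelled on the proof of Haagerup's inequality \cite{Ha}, and the passage from an $\ell^2$ bound to operator norms in Step 6 follows \cite{CHH}. The use of strong convergence to control Laplace spectra is due to Hide and Magee \cite{HM}.

\end{document}
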